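\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\bo}{{\partial \Omega}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Rough elastic media in the plane]{Recovery of rough elastic media in the plane at a fixed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that boundary measurements at one nonzero frequency determine the two
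Lam\'e parameters and the density of a planar isotropic body. It suffices that
$\lambda\in L^\infty$, $\mu\in W^{2,p}$ and $\rho\in L^p$ with $p>4/3$. The proof
averages a matrix version of Bukhgeim's formula over the centre of the phase. It
also applies to the static problem and to the viscosity of a Stokes fluid.
\end{abstract}

\maketitle

\section{Introduction}

Consider an isotropic elastic body occupying a bounded Lipschitz domain
$\Omega\subset\mathbb{R}^2$, with Lam\'e parameters $\lambda,\mu$ and density
$\rho$. If its boundary is displaced by $\bff$ at a frequency $\omega\ge0$, the
displacement $\bu$ in the interior solves
\begin{align}\label{lame}
\left\{\begin{array}{l}
\Div\big(2\mu\,\varepsilon(\bu)+\lambda(\Div\bu)I\big)+\omega^2\rho\,\bu=0
\quad\text{in }\Omega\\
\bu|_\bo=\bff,
\end{array}\right.
\end{align}
where $\varepsilon(\bu)$ is the symmetric part of $\nabla\bu$. When this problem
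is well posed, the Dirichlet to Neumann (DtN) map sends $\bff$ to the traction
\begin{align*}
\Lambda[\bff]=\big(2\mu\,\varepsilon(\bu)+\lambda(\Div\bu)I\big)\mathbf{n},
\end{align*}
with $\mathbf{n}$ the exterior unit normal.

We ask whether $\Lambda$, at a single frequency, determines the three
coefficients. This is the elastic counterpart of Calder\'on's problem. For
$\omega=0$ the linearized question was answered by Ikehata \cite{I90}. In three
dimensions, see \cite{NU94, ER02} for the static problem with $\mu$ close to a
constant, \cite{H93} for the recovery of the density when $\lambda$ and $\mu$ are
constant, and \cite{BHFVZ17} for piecewise constant coefficients.

In the plane the problem is formally determined. For $\omega=0$, Akamatsu,
Nakamura and Steinberg \cite{ANS91} recovered smooth Lam\'e parameters at the
boundary, and Nakamura and Uhlmann \cite{NU93} proved uniqueness near constants.
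In \cite{IY15} Imanuvilov and Yamamoto removed the smallness condition for
sufficiently smooth parameters. In \cite{LUW15} Lai, Uhlmann and Wang treated the
Stokes system for $C^3$ viscosities that agree to first order on the boundary. To
our knowledge two questions have remained open. The first is whether $\lambda$,
$\mu$ and $\rho$ are determined at a fixed $\omega>0$, even if they are smooth.
The second is whether a general discontinuous $\lambda$ is determined when $\mu$
is also unknown, even if $\omega=0$.

The scalar theory is much further developed. For the Schr\"odinger equation,
Bukhgeim \cite{B08} recovered the potential at a point $x$ from solutions that
behave like $e^{i\tau\psi_x}$ for large $\tau$, where
\begin{align*}
\psi_x(z)=\tfrac12(z-x)^2,\qquad z,x\in\C.
\end{align*}
Tejero \cite{T18} observed that the main term of Bukhgeim's formula commutes with
mollification in the centre $x$. The mollified formula therefore sees a smooth
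potential, and it converges where the original one may not. Integration in the
centre was also used by Bl\r{a}sten, Tzou and Wang \cite{BTW20} to prove
uniqueness in $L^p$ for $p>4/3$. That range has recently been extended to $p>1$;
see \cite{CW26, F26}.

Here we bring the averaged formula to elasticity. We write \eqref{lame} as a
first order system in which $\lambda$ and $\rho$ are never differentiated. Some
coefficients of this system lie only in $L^p$ with $p<2$, and we do not estimate
Bukhgeim's formula at any individual centre. Its averages, however, converge, and
they determine the system up to a matrix gauge. We then show that the gauge is
trivial.

We call $(\lambda,\mu,\rho)$ \emph{admissible} if $\lambda\in L^\infty(\Omega)$
and $\mu\in W^{2,p}(\Omega)$ are real, $\mu$ and $\lambda+\mu$ are bounded below
by a positive constant, $\rho\in L^p(\Omega)$ is real or complex, and $\bu=0$ is
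the only $H^1$ solution of \eqref{lame} with $\bff=0$. The last condition always
holds if $\omega=0$.

\begin{theorem}\label{main}
Let $p>4/3$, let $\omega\ge0$ and let $\Omega\subset\mathbb{R}^2$ be a bounded
Lipschitz domain. If two admissible triples $(\lambda_j,\mu_j,\rho_j)$, $j=1,2$,
have the same DtN map at the frequency $\omega$, then
\begin{align*}
\lambda_1=\lambda_2,\qquad \mu_1=\mu_2,\qquad \omega^2\rho_1=\omega^2\rho_2
\qquad\text{a.e. in }\Omega.
\end{align*}
\end{theorem}

This answers both questions. No smallness is required, nothing is assumed known
on the boundary, and $\Omega$ need not be simply connected. The same proof
determines a $W^{2,p}$ viscosity in the Stokes system.

The plan of passing to a Dirac system, determining it up to gauge and removing
the gauge by unique continuation is that of \cite{LUW15}. There the middle step
is a theorem of Albin, Guillarmou, Tzou and Uhlmann \cite{AGTU13}, which needs
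more regularity than we have. The idea of taking a multiple of $\Div\bu$ as an
unknown, so as not to differentiate $\lambda$, appears in work on unique
continuation \cite{LNUW11}.

Section \ref{prelim} contains the first order system, the determination of $\mu$
and $\nabla\mu$ on the boundary, and the estimate for averages over the centre.
In Section \ref{proofMain} we establish the averaged recovery formula and deduce
Theorem \ref{main}. Section \ref{stokes} deals with the Stokes system.

\section{Preliminaries}\label{prelim}

We may assume that $4/3<p<2$. With $p^*=2p/(2-p)$ and $p'=p/(p-1)$ we then have
$p'<4<p^*$ and $2p<p^*$. We identify $\mathbb{R}^2$ with $\C$ and write
$\partial=\frac12(\partial_1-i\partial_2)$, $\db=\frac12(\partial_1+i\partial_2)$.
A complex vector field $\bu=(u^1,u^2)$ is described by the two functions
$u=u^1+iu^2$ and $\tilde u=u^1-iu^2$, so that $\Div\bu=\partial u+\db\tilde u$.
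We set
\begin{align*}
a=\frac1\mu,\quad b=\frac1{\lambda+\mu},\quad c=\frac1{2(a+b)},\quad
\varrho=\frac{\omega^2\rho}4,\quad \nu=\partial\db a+a^2\varrho .
\end{align*}
Thus $a\in W^{2,p}$ and $\nu\in L^p$, while $a$ and $c$ are bounded above and
below by positive constants.

By Korn's inequality and the Fredholm alternative, \eqref{lame} has a unique
solution for each $\bff\in H^{1/2}(\bo)$, and
$\|\bu\|_{H^1}\le C\|\bff\|_{H^{1/2}}$. Writing $P=\frac12(\lambda+\mu)\Div\bu$,
the weak definition of the DtN map reads
\begin{align}\label{weak}
\langle\Lambda[\bff],\bv\rangle
=2\int_\Omega \mu\,(\db u\,\partial\tilde v+\partial\tilde u\,\db v)
+P\Div\bv-2\varrho\,\bu\cdot\bv
\end{align}
for $\bv\in H^1(\Omega)$. All pairings are bilinear. The equation becomes
\begin{align}\label{complexLame}
\partial(\mu\db u)+\db P+\varrho u=0,\quad
\db(\mu\partial\tilde u)+\partial P+\varrho\tilde u=0,\quad
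\partial u+\db\tilde u=2bP.
\end{align}
We will also use the G\r{a}rding inequality
\begin{align}\label{garding}
\|\bff\|_{H^{1/2}(\bo)}^2\le C\,|\langle\Lambda[\bff],\ol{\bff}\rangle|
+C\|\bff\|_{L^2(\bo)}^2.
\end{align}
Indeed, Korn's inequality gives this with $\|\bu\|_{L^{2p'}(\Omega)}$ in the last
term. The map $\bff\mapsto\bu$ is compact from $H^{1/2}$ to $L^{2p'}$, so that
norm is at most $\epsilon\|\bff\|_{H^{1/2}}+C_\epsilon\|\bff\|_{L^2}$ for any
$\epsilon>0$.

Our first lemma converts \eqref{complexLame} into a Dirac system for the column
vectors $U=(U^1,U^2)$ and $V=(V^1,V^2)$ given by
\begin{align}\label{unknowns}
\begin{aligned}
U^1&=\mu\tilde u, & U^2&=a\,(\partial V^1+P)+(\db a)\,U^1,\\
V^1&=\mu u, & V^2&=a\,(\db U^1+P)+(\partial a)\,V^1.
\end{aligned}
\end{align}
Its coefficients are
\begin{align*}
\cA=\begin{pmatrix}0&-c\\ \db^2a&0\end{pmatrix},\quad
\cE=\begin{pmatrix}-\mu\,\partial a&\mu-c\\ -\nu&\mu\,\db a\end{pmatrix},\quad
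\tilde\cE=\begin{pmatrix}-\mu\,\db a&\mu-c\\ -\nu&\mu\,\partial a\end{pmatrix}.
\end{align*}

\begin{lemma}\label{reduction}
Formulas \eqref{unknowns} define a bijection between the solutions
$(\bu,P)\in H^1_{loc}\times L^2_{loc}$ of \eqref{complexLame} and the solutions of
\begin{align}\label{dirac}
\db U=\cA U+\cE V,\qquad \partial V=\ol\cA V+\tilde\cE U
\end{align}
with $U^1,V^1\in H^1_{loc}$ and $U^2,V^2\in L^2_{loc}$.
\end{lemma}

\begin{proof}
From \eqref{unknowns} we get $\partial u+\db\tilde u=U^2+V^2-2aP$. Hence the last
equation in \eqref{complexLame} says that $P=c\,(U^2+V^2)$. For this value of
$P$, the definitions of $V^2$ and $U^2$ are the first rows of the two equations
in \eqref{dirac}. Conversely, given those rows, we define
$P=c\,(U^2+V^2)$, $u=aV^1$ and $\tilde u=aU^1$, and we obtain \eqref{unknowns}.

Let $L\in H^{-1}_{loc}$ be the left side of the first equation in
\eqref{complexLame}. Since $\mu\db u=\db V^1+\mu(\db a)V^1$, we have
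\begin{align*}
aL=a\,\db(\partial V^1+P)+\db a\,\partial V^1+(\nu-\mu|\partial a|^2)V^1 .
\end{align*}
The products make sense because $a$ and $\mu$ belong to $W^{1,p^*}$, and so are
multipliers of $H^{\pm1}_{loc}$. On the other hand,
\begin{align*}
\db U^2=a\,\db(\partial V^1+P)+\db a\,(\partial V^1+P+\db U^1)+(\db^2a)\,U^1 .
\end{align*}
Subtracting, and using $P+\db U^1=\mu V^2-\mu(\partial a)V^1$, we find
\begin{align*}
\db U^2-aL=(\db^2a)\,U^1-\nu V^1+\mu(\db a)V^2.
\end{align*}
So $L=0$ is equivalent to the second row of the equation for $U$. The equation
for $V$ follows on exchanging $\partial$ with $\db$ and $u$ with $\tilde u$.
\end{proof}

From now on we fix two triples as in Theorem \ref{main}, and the subscript
$j=1,2$ indicates the triple. To extend them beyond $\Omega$ we need the
following result. Since $\lambda$ has no boundary values, we use singular test
fields without divergence, which do not see it in \eqref{weak}.

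\begin{lemma}\label{boundary}
The traces of $a_1-a_2$ and $\nabla(a_1-a_2)$ on $\bo$ vanish.
\end{lemma}

\begin{proof}
Extend each $a_j$ to $W^{2,p}(\C)$, and each $\varrho_j$ by zero. Almost every
point of $\bo$, with respect to length, satisfies
\begin{align}\label{density}
\int_{B_s}|\nabla^2a_j|^p+|\varrho_j|^p\le Cs,\qquad s>0,
\end{align}
where $B_s$ is the disc of radius $s$ about that point
\cite[Section 2.4.3]{EG92}. Take such a point as the origin. By the
Poincar\'e and Sobolev inequalities, $a_j$ is within $Cs^{2-1/p}$ of an affine
function on $B_s$. Summing over dyadic radii, we find a real affine function
$\ell_j$ such that
\begin{align}\label{taylor}
|a_j(z)-\ell_j(z)|\le C|z|^{2-1/p},
\end{align}
and the mean of $|\nabla a_j-\nabla\ell_j|$ on $B_s$ tends to zero with $s$.
Consequently, at almost every such point, $\nabla\ell_j$ is the trace of
$\nabla a_j$. It is enough to prove that $\ell_1=\ell_2$.

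For small $r$, the exterior cone condition provides $z_r$ with $|z_r|=r$ and
$|z-z_r|\ge C^{-1}(r+|z|)$ on $\ol\Omega$. Let $\Psi=r^3(z-z_r)^{-2}$. Its
complex derivatives satisfy $\|\Psi'\|_{L^2(\Omega)}\simeq r$ and
$\|\Psi''\|_{L^2(\Omega)}\simeq1$. For a real affine function $\ell$, put
$[\ell]=|\ell(0)|+r|\nabla\ell|$ and define the field $\bv_\ell$ by
\begin{align*}
v_\ell=-(\db\ell)\,\Psi,\qquad \tilde v_\ell=\ell\,\Psi'-(\partial\ell)\,\Psi .
\end{align*}
Then $\Div\bv_\ell=0$, $\db v_\ell=0$ and $\partial\tilde v_\ell=\ell\,\Psi''$.
Direct estimates give
\begin{align}\label{sizes}
|\bv_\ell|\le \frac{C[\ell]\,r^2}{(r+|z|)^{2}},\qquad
\|\bv_\ell\|_{L^2(\bo)}\le Cr^{1/2}[\ell],\qquad
\|\bv_\ell\|_{H^1(\Omega)}\le C[\ell].
\end{align}
We claim that $\|\bv_\ell\|_{H^{1/2}(\bo)}\simeq[\ell]$. The Dirichlet integral
of a holomorphic function is controlled by its trace. Applied to $v_\ell$, this
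gives $r|\nabla\ell|\le C\|\bv_\ell\|_{H^{1/2}}$. Applied to
$\ell(0)\Psi'=\tilde v_\ell-\tilde v_{\ell-\ell(0)}$, it gives
$|\ell(0)|\le C\|\bv_\ell\|_{H^{1/2}}+Cr|\nabla\ell|$. The claim follows.

Let $\bu_1,\bu_2$ be the solutions with a common datum $\bff$. By \eqref{weak},
\begin{align*}
\langle\Lambda_j[\bff],\bv_{\ell_j}\rangle
=2\int_\Omega\mu_j\ell_j\,\Psi''\,\db u_j
-4\int_\Omega\varrho_j\,\bu_j\cdot\bv_{\ell_j}.
\end{align*}
From \eqref{taylor} we have
$\|(\mu_j\ell_j-1)\Psi''\|_{L^2(\Omega)}\le Cr^{2-1/p}=o(r)$. For the second
integral, choose $t\in(1,p)$ so that $\gamma=2/t-1/p$ lies in $(1,2)$. By
\eqref{density} and H\"older's inequality,
$\|\varrho_j\|_{L^t(B_s)}\le Cs^\gamma$. A dyadic decomposition and
\eqref{sizes} then yield $\|\varrho_j\bv_{\ell_j}\|_{L^t}\le Cr^\gamma=o(r)$. As
$H^1(\Omega)\subset L^{t'}(\Omega)$, we arrive at
\begin{align*}
\langle\Lambda_j[\bff],\bv_{\ell_j}\rangle
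=2\int_\Omega\Psi''\,\db u_j+o(r)\,\|\bff\|_{H^{1/2}},
\end{align*}
uniformly in $\bff$. The integral on the right does not depend on $j$, because
$\Psi''$ is holomorphic and $u_1-u_2\in H^1_0(\Omega)$. Since
$\Lambda_1=\Lambda_2$, the function $\ell=\ell_1-\ell_2$ satisfies
\begin{align*}
|\langle\Lambda_1[\bff],\bv_\ell\rangle|\le o(r)\,\|\bff\|_{H^{1/2}}.
\end{align*}
We take $\bff=\ol{\bv_\ell}$ and use \eqref{garding} and \eqref{sizes} to obtain
$[\ell]^2\le o(r)[\ell]+Cr[\ell]^2$. Thus $|\ell(0)|+r|\nabla\ell|=o(r)$, which
forces $\ell=0$.
\end{proof}

Let $D$ and $D'$ be concentric discs with $\ol\Omega\subset D$ and
$\ol D\subset D'$. We extend $a_1$ to a function in $W^{2,p}(D)$ with a positive
lower bound. On $D\setminus\Omega$ we set $a_2=a_1$, $b_j=1$ and $\varrho_j=0$.
By Lemma \ref{boundary}, $a_2\in W^{2,p}(D)$. The matrices
$\cA_j,\cE_j,\tilde\cE_j$ are now defined on $D$, and we extend them by zero.

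Take a solution of \eqref{complexLame} in $D$ for $j=1$, and replace it inside
$\Omega$ by the solution for $j=2$ with the same trace. The tractions agree, so
the result solves the equation for $j=2$ in $D$. By Lemma \ref{reduction}, this
proves the following.
\begin{itemize}
\item[(R)] Every solution of \eqref{dirac} in $D$ for $j=1$ coincides on
$D\setminus\ol\Omega$ with a solution for $j=2$, of the same local regularity.
\end{itemize}

The two components of $U$ have different regularity, and we measure them with
the weight
\begin{align*}
m=1+\mathbf{1}_D\sum_{j=1,2}\big(|\nabla a_j|+|\nabla^2a_j|^{1/2}
+|\varrho_j|^{1/2}\big)\in L^{2p}(D').
\end{align*}
Let $X$ and $Y$ be the Hilbert spaces of $\C^2$-valued functions on $D'$ with
\begin{align*}
\|U\|_X^2=\|mU^1\|_{L^2}^2+\|U^2\|_{L^2}^2,\qquad
\|F\|_Y^2=\|F^1\|_{L^2}^2+\|F^2/m\|_{L^2}^2 .
\end{align*}
Matrix-valued functions are measured column by column. Multiplication by
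$\cA_j$, $\cE_j$, $\tilde\cE_j$, or by any bounded matrix, maps $X$ boundedly to
$Y$.

Let $\cC$ and $\ol\cC$ denote convolution with $1/(\pi z)$ and
$1/(\pi\ol z)$. They act on elements of $Y$ extended by zero, and they are
compact from $Y$ to $X$. Indeed, $\cC F^1$ lies in $H^1(D')$, which embeds
compactly in $L^{2p'}$. Also $F^2\in L^{t_0}$ with $t_0=2p/(p+1)>1$, so
$\cC F^2$ lies in $W^{1,t_0}(D')$, which embeds in $L^{2p}$ and compactly in
$L^2$.

The operator $I-\cC\cA_j$ may have a kernel. The next lemma removes it by a
change of the coefficients outside $D$.

\begin{lemma}\label{transport}
There is a smooth traceless matrix $\cB$, compactly supported in
$D'\setminus\ol D$, such that $I-\cC(\cA_j+\cB)$ is invertible on $X$ for
$j=1,2$. The solution of
\begin{align*}
M_j=I+\cC\big((\cA_j+\cB)M_j\big)
\end{align*}
has determinant one. Its first row is in $W^{1,p^*}_{loc}(\C)$ and its second
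row is in $W^{1,p}_{loc}(\C)$.
\end{lemma}

\begin{proof}
Let $\cA$ be $\mathbf{1}_G\cA_j$, for some open set $G$, plus a bounded traceless
matrix supported in $D'$. Suppose that $U\in X$ and that $U-\cC(\cA U)$ is
constant. As above, both components of $U$ are in $L^{2p}_{loc}$. Then
$\db U^1\in L^{2p}$, so $U^1$ is bounded. It follows that $\db U^2\in L^p$, so
$U^2\in W^{1,p}_{loc}\subset L^{p^*}_{loc}$, and finally
$U^1\in W^{1,p^*}_{loc}$.

This regularity justifies the product rule. Since $\cA$ is traceless, the
determinant of two solutions of $\db U=\cA U$ is holomorphic. In particular, a
solution of $M=I+\cC(\cA M)$ has $\det M=1$, by Liouville's theorem. Then $M^{-1}$
is the adjugate of $M$, and $M^{-1}U$ is holomorphic for every solution $U$. It
remains to construct $\cB$.

Fix $j$. As $\cC$ is compact, $\|\cC\mathbf{1}_G\|_{Y\to X}\to0$ when a disc $G$
shrinks to a point. A Neumann series therefore gives, near each point of $\C$, a
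solution of $\db M=\cA_jM$ with determinant one. On overlaps these solutions
differ by holomorphic right factors, which define a holomorphic vector bundle on
$\C$. Every holomorphic vector bundle on a noncompact Riemann surface is trivial
\cite[Theorem 30.4]{F81}. Hence there is a solution $M^0$ on all of $\C$ whose
determinant is entire and has no zeros. Dividing the first column by it, we may
assume that $\det M^0=1$.

Outside $\ol D$, the matrix $M^0$ is holomorphic. The group $SL_2(\C)$ is
connected and simply connected. So there is an $SL_2(\C)$-valued $\hat M$, smooth
outside $\ol D$, equal to $M^0$ near $\ol D$ and to $I$ outside a compact subset
of $D'$. Let $\cB_j=(\db\hat M)\hat M^{-1}$ outside $\ol D$, and $\cB_j=0$ on
$\ol D$. If $U=\cC((\cA_j+\cB_j)U)$, then $\hat M^{-1}U$ is entire and vanishes at
infinity, so $U=0$. By the Fredholm alternative, $I-\cC(\cA_j+\cB_j)$ is
invertible.

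Finally, consider $\cB=(1-s)\cB_1+s\cB_2$ with $s\in\C$. By the analytic Fredholm
theorem, each of the two operators $I-\cC(\cA_j+\cB)$ is invertible for $s$
outside a discrete set. We choose $s$ outside both sets.
\end{proof}

Henceforth $\cA_j$ stands for $\cA_j+\cB$. This changes nothing in $D$, and the
two systems still agree outside $\Omega$.

Let $\phi_x=\psi_x+\ol{\psi_x}$ and $e_x=e^{i\tau\phi_x}$. The main term in
Bukhgeim's formula is
\begin{align*}
T^\tau[g](x)=\frac\tau\pi\int_{\C} e_x(z)\,g(z)\,dz,
\end{align*}
where $dz$ is Lebesgue measure. This is a convolution, with Fourier multiplier
$e^{-i(\xi_1^2-\xi_2^2)/(4\tau)}$. For Schwartz functions $g$ it follows that
\begin{align}\label{multiplier}
|T^\tau[g]|\le C\int|\hat g|\,d\xi,\qquad
|T^\tau[g]-g|\le\frac C\tau\int|\xi|^2|\hat g|\,d\xi.
\end{align}
By the first bound and density,
\begin{align}\label{weakLimit}
\lim_{\tau\to\infty}\,\sup_{x\in\C}\Big|\int e_x\,g\,dz\Big|=0,
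\qquad g\in L^1(\C).
\end{align}
Averaging over the centre produces a rate of decay that is not available in
\eqref{weakLimit}.

\begin{lemma}\label{average}
Let $0<\kappa<3-4/p$, and let $F^1\in L^{p^*}$ and $F^2\in L^p$ be supported in
$\ol D$. Then
\begin{align*}
\int_{D'}\|\cC(e_xF)\|_X^2\,dx
\le C\,\tau^{-1-\kappa}\big(\|F^1\|_{L^{p^*}}+\|F^2\|_{L^p}\big)^2,
\end{align*}
and the same holds for $\ol\cC$.
\end{lemma}

\begin{proof}
Let $t=4/(3-\kappa)$, so that $4/3<t<p$ and $4/t'=1+\kappa$. We have
\begin{align*}
\phi_x(\zeta)=\phi_0(\zeta)-2(x_1\zeta_1-x_2\zeta_2)+\phi_0(x).
\end{align*}
Thus, for a scalar function $g$ and fixed $z$, $|\cC(e_xg)(z)|$ is the modulus of
the Fourier transform of $e_0g/(\pi(z-\cdot))$ at $2\tau(x_1,-x_2)$. By the
H\"older and Hausdorff--Young inequalities in $x$,
\begin{align*}
\int_{D'}|\cC(e_xg)(z)|^2\,dx\le C\tau^{-4/t'}\,\Gamma_g(z)^2,\qquad
\Gamma_g=\big(|g|^t*|\cdot|^{-t}\big)^{1/t}.
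\end{align*}
Since $1/t-1/p^*>1/2$, H\"older's inequality gives
$\|\Gamma_g\|_{L^\infty(D')}\le C\|g\|_{L^{p^*}}$. Next, define $s\ge1$ by
$1/s=1+t/2-t/p$. Then $st<2$, so $|\cdot|^{-t}\in L^s_{loc}$, and Young's
inequality gives $\|\Gamma_g\|_{L^2(D')}\le C\|g\|_{L^p}$. We now integrate in
$z$, with the weight $m^2\in L^1$ when $g=F^1$ and with no weight when $g=F^2$.
The proof for $\ol\cC$ is identical.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofMain}

We first work with one triple and omit the index $j$. We look for $2\times2$
matrices $U,V$, with columns in $X$, such that
\begin{align}\label{cgo}
U=\cC(\cA U+e_x\cE V),\qquad V=I+\ol\cC(\ol\cA V+\ol{e_x}\,\tilde\cE U).
\end{align}
These formulas extend $U$ and $V$ to the whole plane. The columns of
$(e^{-i\tau\psi_x}U,\,e^{i\tau\ol{\psi_x}}V)$ then solve \eqref{dirac}, and they
are our Bukhgeim solutions. In analogy with \cite{T18}, we set
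\begin{align*}
BI_\tau(x)=\tau\lim_{|z|\to\infty}z\,U(z).
\end{align*}
Fix a nonnegative $\varphi\in C_0^\infty$ of integral one, supported in the unit
disc, and let $\varphi_\sigma=\sigma^{-2}\varphi(\cdot/\sigma)$. The averages of
$BI_\tau$ recover the matrix
\begin{align*}
\cN=M^{-1}\cE\,\ol M\in L^p(\C).
\end{align*}

\begin{theorem}\label{formula}
There is $\tau_0$ such that \eqref{cgo} has a unique solution for all
$\tau\ge\tau_0$ and $x\in\C$, and $V\to\ol M$ in $X$ as $\tau\to\infty$.
Moreover, if $0<\kappa<3-4/p$ and $\sigma=\tau^{-\kappa/4}$, then
\begin{align*}
\lim_{\tau\to\infty}\varphi_\sigma*BI_\tau(x)=\cN(x)\qquad\text{for a.e. }x\in D.
\end{align*}
\end{theorem}

\begin{proof}
By Lemma \ref{transport}, the operators $R=(I-\cC\cA)^{-1}\cC$ and
$\ol R=(I-\ol\cC\,\ol\cA)^{-1}\ol\cC$ are compact from $Y$ to $X$. System
\eqref{cgo} is equivalent to
\begin{align*}
V=\ol M+\ol R(\ol{e_x}\,\tilde\cE U),\qquad
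U=R(e_x\cE\ol M)+R\,e_x\,\cE\ol R\,(\ol{e_x}\,\tilde\cE U).
\end{align*}
By \eqref{weakLimit}, multiplication by $e_x$ tends to zero in the weak operator
topology of $Y$, uniformly in $x$. It appears between the compact operators $R$
and $\cE\ol R$, so $\|R\,e_x\,\cE\ol R\|_{Y\to X}\to0$ uniformly in $x$. For large
$\tau$ there is therefore a unique solution, which depends continuously on $x$
and satisfies
\begin{align}\label{correction}
\|U\|_X+\|V-\ol M\|_X\le C\,\|\cC(e_x\cE\ol M)\|_X.
\end{align}
The right side tends to zero, by \eqref{weakLimit} and the compactness of $\cC$.

The first row of $U$ is in $H^1_{loc}$ and the second is in $W^{1,t_0}_{loc}$.
Together with Lemma \ref{transport}, this allows us to use the product rule, and
we get $\db(M^{-1}U)=e_xM^{-1}\cE V$. At infinity $M\to I$ and $U\to0$, so
$M^{-1}U=\cC(e_xM^{-1}\cE V)$. Hence
\begin{align}\label{split}
BI_\tau(x)=T^\tau[\cN](x)+\frac\tau\pi\int e_x\,M^{-1}\cE\,(V-\ol M)\,dz .
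\end{align}

To estimate the remainder, write $V-\ol M=\ol\cC G$, where
$G=\ol\cA(V-\ol M)+\ol{e_x}\,\tilde\cE U$. By \eqref{correction},
\begin{align*}
\|G\|_Y\le C\,\|\cC(e_x\cE\ol M)\|_X .
\end{align*}
The first row of $M$ is bounded and the second is in $L^{p^*}_{loc}$. Since
$2p<p^*$, the first row of $\cE\ol M$ is in $L^{p^*}$ and the second is in $L^p$.
Likewise, each row $(w^1,w^2)$ of $M^{-1}\cE$ has $w^1\in L^p$ and
$w^2\in L^{p^*}$. For a column $(G^1,G^2)$ of $G$, Fubini's theorem and the
Cauchy--Schwarz inequality give
\begin{align*}
\Big|\sum_{i=1,2}\int e_xw^i\,\ol\cC G^i\Big|
=\Big|\sum_{i=1,2}\int\ol\cC(e_xw^i)\,G^i\Big|
\le\big\|\ol\cC\big(e_x(w^2,w^1)\big)\big\|_X\,\|G\|_Y .
\end{align*}
The remainder is thus at most $C\tau$ times a sum of products of two norms, and
Lemma \ref{average} applies to each of them. By the Cauchy--Schwarz inequality in
$x$,
\begin{align}\label{remainder}
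\int_{D'}\big|BI_\tau(x)-T^\tau[\cN](x)\big|\,dx\le C\tau^{-\kappa}.
\end{align}

For the main term we follow \cite{T18}. As $T^\tau$ is a convolution,
$\varphi_\sigma*T^\tau[\cN]=T^\tau[\varphi_\sigma*\cN]$. We apply the second
bound in \eqref{multiplier} to $g=\varphi_\sigma*\cN$, for which
$\int|\xi|^2|\hat g|\le C\sigma^{-4}\|\cN\|_{L^1}$. Combined with
\eqref{remainder}, this shows that for $x\in D$ and small $\sigma$,
\begin{align*}
|\varphi_\sigma*BI_\tau(x)-\varphi_\sigma*\cN(x)|
\le C\sigma^{-4}\tau^{-1}+C\sigma^{-2}\tau^{-\kappa}.
\end{align*}
For $\sigma=\tau^{-\kappa/4}$ the right side tends to zero, since $\kappa<1$. The
stated limit therefore holds at every Lebesgue point of $\cN$ in $D$.
\end{proof}

We now compare the two triples. Let $\tau$ be large. Apply (R) to the columns of
the Bukhgeim solution for $j=1$, and remove the exponential factors. We obtain a
pair that equals $(U_1,V_1)$ outside $\ol\Omega$, has columns in $X$, and solves
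\begin{align*}
\db U=\cA_2U+e_x\cE_2V,\qquad \partial V=\ol{\cA_2}V+\ol{e_x}\,\tilde\cE_2U
\end{align*}
in the whole plane. By Liouville's theorem it satisfies \eqref{cgo} for $j=2$, so
by uniqueness it is $(U_2,V_2)$. Therefore
\begin{align*}
(U_1,V_1)=(U_2,V_2)\quad\text{outside }\ol\Omega,
\end{align*}
and the two triples have the same function $BI_\tau$. Theorem \ref{formula} now
gives $M_1=M_2$ on $D\setminus\ol\Omega$ and $\cN_1=\cN_2$ on $D$. In terms of
$H=M_2M_1^{-1}$, we have shown that in $D$
\begin{align}\label{gauge}
\db H=\cA_2H-H\cA_1,\qquad H\cE_1=\cE_2\ol H,\qquad
H=I\ \text{ outside }\ol\Omega .
\end{align}
The first identity comes from the product rule. It is justified by Lemma
\ref{transport} and $p'<p^*$, which give $H_{12}\in W^{1,p^*}(D)$,
$H_{11},H_{22}\in W^{1,p}(D)$ and $H_{21}\in W^{1,1}(D)$.

\begin{lemma}\label{rigidity}
We have $H=I$ and $a_1=a_2$ in $D$.
\end{lemma}

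\begin{proof}
Consider the functions
\begin{align*}
d=a_2-a_1,\quad h=H_{12},\quad k=H_{21}-\db d,\quad Z=(H_{11}-1,\,H_{22}-1,\,d),
\end{align*}
all supported in $\ol\Omega$, and the weights
\begin{align*}
n=1+|\nabla a_1|+|\nabla a_2|\in L^{p^*},\qquad
N=|\nabla^2a_1|+|\nabla^2a_2|+|\nu_1|\in L^p.
\end{align*}
The first identity in \eqref{gauge} reads
\begin{align*}
\db H_{11}&=-c_2H_{21}-(\db^2a_1)h, &
\db h&=c_1H_{11}-c_2H_{22},\\
\db H_{22}&=c_1H_{21}+(\db^2a_2)h, &
\db k&=(\db^2a_2)(H_{11}-1)-(\db^2a_1)(H_{22}-1).
\end{align*}
To close this system we must control $c_1-c_2$ and $\nabla d$. This is done by
the first row of $H\cE_1=\cE_2\ol H$. Its second entry is
\begin{align*}
(\mu_1-c_1)H_{11}+\mu_1(\db a_1)h
=(\mu_2-c_2)\ol{H_{22}}-\mu_2(\partial a_2)\ol h .
\end{align*}
As $|\mu_1-\mu_2|\le C|d|$, this gives $|c_1-c_2|\le C(|Z|+n|h|)$. Its first
entry is
\begin{align*}
-\mu_1(\partial a_1)H_{11}-\nu_1h
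=-\mu_2(\partial a_2)\ol{H_{11}}+(\mu_2-c_2)\ol{H_{21}}.
\end{align*}
Since $d$ is real, $\ol{H_{21}}=\ol k+\partial d$. Substituting and collecting the
terms in $\partial d$, we obtain
\begin{align*}
c_2\,\partial d={}&(\mu_2-c_2)\ol k+\nu_1h+(\mu_1-\mu_2)\partial a_1\\
&+\mu_1(\partial a_1)(H_{11}-1)-\mu_2(\partial a_2)(\ol{H_{11}}-1).
\end{align*}
Because $c_2$ is bounded below, $|\nabla d|\le C(|k|+n|Z|+N|h|)$. Altogether,
\begin{align}\label{closed}
\begin{aligned}
|\db h|&\le C(|Z|+n|h|),\qquad |\db k|\le CN|Z|,\\
|\db Z|&\le C(|k|+n|Z|+N|h|).
\end{aligned}
\end{align}

Suppose that $h,k,Z$ do not all vanish, and let $\beta$ be the maximum of
$\Real z$ on the union of their supports. For small $\eta>0$, let
$S=\{z\in D:\beta-2\eta<\Real z<\beta\}$. Let $\chi$ be a smooth function with
values in $[0,1]$, equal to $0$ for $\Real z\le\beta-2\eta$ and to $1$ for
$\Real z\ge\beta-\eta$. For $s>0$, denote by $h_s,k_s,Z_s$ the products of
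$h,k,Z$ with $\chi e^{s(z-\beta+\eta)}$.

These functions are supported in $\ol S$, so each is the Cauchy transform of its
$\db$ derivative. They satisfy \eqref{closed} up to terms containing $\db\chi$.
Those terms are bounded independently of $s$, in $L^{p^*}$, $L^1$ and $L^p$
respectively, because the exponential has modulus at most one where
$\db\chi\ne0$. For $g$ supported in $\ol S$ we have
\begin{align*}
\|\cC g\|_{L^\infty(S)}\le\epsilon\|g\|_{L^{p^*}},\quad
\|\cC g\|_{L^p(S)}\le\epsilon\|g\|_{L^1},\quad
\|\cC g\|_{L^{p^*}}\le C\|g\|_{L^p},
\end{align*}
where $\epsilon\to0$ as $\eta\to0$. The first two follow from the H\"older and
Minkowski inequalities, and the third is the Hardy--Littlewood--Sobolev
inequality. Using $p'<p^*$ and $1/p=1/2+1/p^*$, we deduce that
\begin{align*}
\|h_s\|_{L^\infty}&\le C\epsilon\big(\|Z_s\|_{L^{p^*}}+\|h_s\|_{L^\infty}\big)+C_\eta,\\
\|k_s\|_{L^p}&\le C\epsilon\,\|Z_s\|_{L^{p^*}}+C_\eta,\\
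\|Z_s\|_{L^{p^*}}&\le C\big(\|k_s\|_{L^p}+\|n\|_{L^2(S)}\|Z_s\|_{L^{p^*}}
+\|N\|_{L^p(S)}\|h_s\|_{L^\infty}\big)+C_\eta .
\end{align*}
Here $C$ is independent of $\eta$ and $s$, and $C_\eta$ is independent of $s$.
All three norms are finite. We insert the second inequality in the third, add
the first, and fix $\eta$ small enough to absorb the norms on the right. The
three norms then remain bounded as $s\to\infty$. This is possible only if
$h,k,Z$ vanish for $\Real z>\beta-\eta$, which contradicts the choice of $\beta$.

Hence $h,k,Z$ vanish identically. In particular $d=0$, so that $H_{21}=k=0$ and
$H=I$.
\end{proof}

By Lemma \ref{rigidity} and \eqref{gauge}, $\mu_1=\mu_2$ and $\cE_1=\cE_2$. The
upper right entries give $c_1=c_2$, so $\lambda_1=\lambda_2$. The lower left
entries give $\nu_1=\nu_2$, so $\varrho_1=\varrho_2$. This proves Theorem
\ref{main}. \qed

\begin{remark}
The exponent $4/3$ enters twice. It makes the decay in Lemma \ref{average} faster
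than $\tau^{-1}$, and it makes the product $N|Z|$ in \eqref{closed} integrable.
We do not claim that it is optimal. The argument does not cover discontinuous
shear moduli.
\end{remark}

\section{The incompressible case}\label{stokes}

The parameter $\lambda$ entered the first order system only through $c$, which
has the finite limit $\mu/2$ as $\lambda\to\infty$. The limiting equations are
those of a Stokes fluid with viscosity $\mu$ and pressure $\Pi$,
\begin{align}\label{stokesEq}
\Div\big(2\mu\,\varepsilon(\bu)-\Pi I\big)=0,\qquad\Div\bu=0
\qquad\text{in }\Omega.
\end{align}
The Cauchy data of \eqref{stokesEq} are the pairs
$\big(\bu|_\bo,(2\mu\,\varepsilon(\bu)-\Pi I)\mathbf{n}\big)$ arising from
solutions $(\bu,\Pi)\in H^1\times L^2$.

\begin{theorem}
Let $p>4/3$, let $\Omega\subset\mathbb{R}^2$ be a bounded Lipschitz domain and let
$\mu_1,\mu_2\in W^{2,p}(\Omega)$ be real and positive on $\ol\Omega$. If the two
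Stokes systems have the same set of Cauchy data, then $\mu_1=\mu_2$.
\end{theorem}

\begin{proof}
System \eqref{stokesEq} is \eqref{complexLame} with $b=0$, $\varrho=0$ and
$P=-\Pi/2$. Then $c=\mu/2$ is bounded above and below, and Lemma \ref{reduction}
holds as it stands.

For every $\bff\in H^{1/2}(\bo)$ with $\int_\bo\bff\cdot\mathbf{n}=0$ there is a
solution with trace $\bff$. Its velocity is unique and satisfies
$\|\bu\|_{H^1}\le C\|\bff\|_{H^{1/2}}$. The pressure drops out of \eqref{weak}
when $\Div\bv=0$, so $\langle\Lambda[\bff],\bv\rangle$ is well defined for such
$\bv$ and is determined by the Cauchy data. Inequality \eqref{garding} holds for
these $\bff$, with the same proof. In Lemma \ref{boundary} we only used the test
fields $\bv_\ell$ and the datum $\ol{\bv_\ell}$, and all of them have zero
divergence. That lemma therefore remains valid.

We extend $a_j$ to $D$ as before, now with $b_j=0$ throughout. A solution in $D$
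for $j=1$ can be replaced inside $\Omega$ by a solution for $j=2$ with the same
Cauchy data, and this gives (R). The rest of the proof of Theorem \ref{main}
used only (R) and the form of the matrices in \eqref{dirac}. Hence Lemma
\ref{rigidity} applies, and $\mu_1=\mu_2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANS91} M. Akamatsu, G. Nakamura and S. Steinberg, Identification of
Lam\'e coefficients from boundary observations, \emph{Inverse Problems} 7 (1991).

\bibitem{AGTU13} P. Albin, C. Guillarmou, L. Tzou and G. Uhlmann, Inverse
boundary problems for systems in two dimensions, \emph{Ann. Henri Poincar\'e} 14
(2013).

\bibitem{BHFVZ17} E. Beretta, M. V. de Hoop, E. Francini, S. Vessella and
J. Zhai, Uniqueness and Lipschitz stability of an inverse boundary value problem
for time-harmonic elastic waves, \emph{Inverse Problems} 33 (2017).

\bibitem{BTW20} E. Bl\r{a}sten, L. Tzou and J.-N. Wang, Uniqueness for the
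inverse boundary value problem with singular potentials in 2D, \emph{Math. Z.}
295 (2020).

\bibitem{B08} A. L. Bukhgeim, Recovering a potential from Cauchy data in the
two-dimensional case, \emph{J. Inverse Ill-Posed Probl.} 16 (2008).

\bibitem{CW26} C. I. C\^arstea and J.-N. Wang, Uniqueness for the inverse
Schr\"odinger problem in the plane with $L^p$ potentials, $p>1$,
arXiv:2609.28046.

\bibitem{ER02} G. Eskin and J. Ralston, On the inverse boundary value problem for
linear isotropic elasticity, \emph{Inverse Problems} 18 (2002).

\bibitem{EG92} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine
properties of functions}, CRC Press, 1992.

\bibitem{F26} A. Feizmohammadi, The planar Calder\'on problem for $L^p$
potentials, arXiv:2609.28047.

\bibitem{F81} O. Forster, \emph{Lectures on Riemann surfaces}, Springer, 1981.

\bibitem{H93} P. H\"ahner, A uniqueness theorem in inverse scattering of elastic
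waves, \emph{IMA J. Appl. Math.} 51 (1993).

\bibitem{I90} M. Ikehata, Inversion formulas for the linearized problem for an
inverse boundary value problem in elastic prospection, \emph{SIAM J. Appl. Math.}
50 (1990).

\bibitem{IY15} O. Yu. Imanuvilov and M. Yamamoto, Global uniqueness in inverse
boundary value problems for the Navier--Stokes equations and Lam\'e system in two
dimensions, \emph{Inverse Problems} 31 (2015).

\bibitem{LUW15} R.-Y. Lai, G. Uhlmann and J.-N. Wang, Inverse boundary value
problem for the Stokes and the Navier--Stokes equations in the plane,
\emph{Arch. Ration. Mech. Anal.} 215 (2015).

\bibitem{LNUW11} C.-L. Lin, G. Nakamura, G. Uhlmann and J.-N. Wang, Quantitative
strong unique continuation for the Lam\'e system with less regular coefficients,
\emph{Methods Appl. Anal.} 18 (2011).

\bibitem{NU93} G. Nakamura and G. Uhlmann, Identification of Lam\'e parameters by
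boundary measurements, \emph{Amer. J. Math.} 115 (1993).

\bibitem{NU94} G. Nakamura and G. Uhlmann, Global uniqueness for an inverse
boundary problem arising in elasticity, \emph{Invent. Math.} 118 (1994); erratum,
152 (2003).

\bibitem{T18} J. Tejero, Reconstruction of rough potentials in the plane,
arXiv:1811.09481.

\end{thebibliography}

\end{document}
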